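# The exact amplitude of the critical isotherm in the planar Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** At the critical temperature, the magnetization of the square-lattice Ising model in a small field $H$ is asymptotic to a constant multiple of $H^{1/15}$. In 1994 Fateev predicted the constant from Zamolodchikov's $E_8$ scattering theory. We prove this prediction: $M(H)\sim 1.058986\ldots\,H^{1/15}$, where the constant is an explicit product of Gamma values. We first identify the spin correlations with Coulomb-gas integrals. Pairing two kernels with complementary exponents then produces a squared Vandermonde determinant. For a suitable field profile, this turns every term of the expansion in the field into a positive Mellin–Barnes integral. The large-field behavior of the resulting series is governed by a concave variational problem, which we solve explicitly.

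## 1. Introduction

### 1.1 Background

Consider the Ising model on $\mathbb Z^2$ with formal weight $\exp(J_c\sum_{x\sim y}\sigma_x\sigma_y+H\sum_x\sigma_x)$, where $J_c=\frac12\ln(1+\sqrt2)$. Let $M(H)$ be the mean of $\sigma_0$ for $H>0$. The classical solutions of the model require $H=0$, and no formula for $M(H)$ is known.

Zamolodchikov [Z] argued that the scaling limit as $H\downarrow0$ is an integrable field theory with eight particles. Fateev [F] derived its free energy from the Bethe ansatz, and hence predicted $\lim H^{-1/15}M(H)$. See [CH] for the lattice normalization and numerical tests. The derivation assumes the conjectured scattering theory.

In the mathematical literature, Camia, Garban and Newman proved that $M(H)\asymp H^{1/15}$ [CGN1] and constructed the continuum field [CGN2]. The closest result to ours is due to Camia, Jiang and Newman [CJN, Theorem 4]. They showed that the limit exists in $(0,\infty)$, without determining it.

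### 1.2 Spin correlations and the large-field barrier

Write $\langle\cdot\rangle$ for the state at $H=0$. For distinct $z_1,\dots,z_{2n}\in\mathbb C$, put
$$S_n(z):=\Big(2^{-n}\sum_{\eta\in\{\pm1\}^{2n},\ \sum\eta_i=0}\ \prod_{i<j}|z_i-z_j|^{\eta_i\eta_j/2}\Big)^{1/2}.\tag{1.1}$$
We use the following known facts about the model.

- As $\delta\to0$, $\delta^{-n/4}\langle\sigma_{z_1/\delta}\cdots\sigma_{z_{2n}/\delta}\rangle\to C_\sigma^{2n}S_n(z)$ [D, CHI]. Here $C_\sigma^2=2^{5/24}e^{3\zeta'(-1)}$ is Wu's two-point constant [MW].
- We have $\langle\sigma_0\sigma_x\rangle\le C(1+|x|)^{-1/4}$. With plus boundary conditions at distance $r$, the mean spin is at most $Cr^{-1/8}$ [CHI].
- The GKS and GHS inequalities hold. So does the Gaussian inequality [N], which bounds a $2n$-point function by the sum over pairings of products of two-point functions.

For a field $h:\mathbb C\to[0,\infty]$, the continuum partition function is
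$$Z(h):=\sum_{n\ge0}Z_n(h),\qquad Z_n(h):=\frac1{(2n)!}\int_{\mathbb C^{2n}}S_n(z)\prod_i h(z_i)\,d^2z_i .$$
Each integrand is explicit. The amplitude, however, is determined by the growth of $Z(th)$ as $t\to\infty$, and so requires control of these integrals as $n\to\infty$.

**Main message of this paper.** For one family of fields, all the integrals can be transformed into a tractable form. Specifically:

- $S_n$ is a convergent Coulomb-gas integral (Theorem 2.3);
- for this family, $Z_n$ is an $n$-fold Mellin–Barnes integral (Theorem 2.4);
- the sum over $n$ obeys a variational formula (Theorem 2.5), whose large-field limit is Fateev's constant (Theorems 2.1 and 2.2).

We make no claim about the $E_8$ mass spectrum.

### 1.3 Where the Vandermonde factor comes from

Our approach has a parallel in Chatterjee's work on timelike Liouville theory [C]. At one special coupling, his Coulomb-gas coefficients contain $|\Delta(y)|^2$, where $\Delta(y)=\prod_{i<j}(y_i-y_j)$. This makes them computable, and a Mellin–Barnes representation then reaches a regime that the series itself hides.

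The Ising exponents are $3$ and $3/4$ rather than $2$. We supply the missing power by integrating against functions that carry the complementary exponent. Each integration then contains $|\Delta|^2$, and a duality formula of Baseilhac, Fateev and Litvinov [BF, FL] applies.

Several ideas are borrowed.

- Our auxiliary functions are complex analogues of the Calogero–Sutherland wave functions of [HR]. Complementary exponents appear for Baxter operators in [BDKK], and a complex two-particle model is treated in [BSS].
- Lemmas 4.5 and 4.6 are modeled on Littlewood-type identities [K, M] and on vanishing integrals [RV].
- Jack polynomials were applied to a one-dimensional plasma in [FLS].
- The limit in Theorem 2.5 is of Nekrasov–Shatashvili type [NS].

**Organization.** The theorems are in §2 and an outline is in §3. Proofs occupy §4, with four auxiliary lemmas deferred to the Appendix.

## 2. Results

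### 2.1 The magnetization and the free energy

Let $\gamma(x):=\Gamma(x)/\Gamma(1-x)$, and set
$$A:=4\pi^2\gamma(\tfrac34)\gamma(\tfrac{13}{16})^2,\qquad \Gamma_*:=\gamma(\tfrac13)\gamma(\tfrac15)\gamma(\tfrac7{15}),\qquad f_*:=\frac{\Gamma_*A^{8/15}}{2\pi}=1.197733\ldots$$
The next two theorems are proved in §4.4.

**Theorem 2.1.** *We have*
$$\lim_{H\downarrow0}\frac{M(H)}{H^{1/15}}=\frac{16}{15}\,f_*\,C_\sigma^{16/15}=1.058986\ldots$$

Since $M$ is concave, this asymptotic relation can be differentiated, which also gives the amplitude of the susceptibility.

**Theorem 2.2.** *For every square $Q$, $\lim_{t\to\infty}t^{-16/15}\ln Z(t1_Q)=f_*|Q|$.*

This is Fateev's formula. For the unit square, $Z(t1_Q)$ is the moment generating function of the total magnetization $X$ of the continuum field, normalized by (1.1). The Gärtner–Ellis theorem therefore gives
$$\ln\mathbb P(X>x)\sim-\tfrac1{16}\big(15/(16f_*)\big)^{15}x^{16}.$$
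The exponent $16$ was found in [CGN2].

### 2.2 Spin correlations as Coulomb-gas integrals

The following representation is predicted by the formalism of Dotsenko and Fateev [DF]. We prove it in §4.1.

**Theorem 2.3.** *For distinct points, $S_n(z)=\gamma(\frac14)^{-2n}|\Delta(z)|^{3/4}I_n(z)$, where*
$$I_n(z):=\frac1{\pi^nn!}\int_{\mathbb C^n}|\Delta(y)|^3\prod_{k,j}|y_k-z_j|^{-3/2}\prod_kd^2y_k .$$

### 2.3 A Mellin–Barnes formula

A *weight* is a pair $(\lambda,\lambda')\in\mathbb C^2$ with $\lambda-\lambda'\in\mathbb Z$. We denote it by $\lambda$, and in rational expressions it stands for its first component. A real number $c$ is the weight $(c,c)$, and $\mathbf e:=(1,0)$. Put
$$[x]^\lambda:=x^\lambda\bar x^{\lambda'},\qquad \Re\lambda:=\tfrac12\operatorname{Re}(\lambda+\lambda'),\qquad\gamma(\lambda):=\Gamma(\lambda)/\Gamma(1-\lambda').$$
Then $\gamma(\lambda+\mathbf e)=\lambda\gamma(\lambda)$ and $\gamma(\lambda)\gamma(1-\lambda)=(-1)^{\lambda-\lambda'}$. By Stirling's formula, $|\gamma(\lambda)|\sim|\lambda|^{2\Re\lambda-1}$ as $\lambda\to\infty$ with $\Re\lambda$ bounded.

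Let $\mathbb L$ be the set of weights $\nu=(\frac{m+ip}2,\frac{-m+ip}2)$ with $k=(p,m)\in\mathbb R\times\mathbb Z$. We identify $\nu$ with $k$, and write $\int dk=\sum_m\int dp$ and $d\nu=dk/4\pi$. Let $\mathbb L_+$ be the part where $m>0$, or $m=0$ and $p>0$. Define
$$r(\lambda):=\frac{\gamma(\lambda+\frac38)}{\gamma(\lambda)},\qquad R_\epsilon(\nu):=\frac{r(\nu)}{r(\nu+\epsilon)},\qquad Y(\nu):=A\,\big|\gamma(\nu+\tfrac1{16})\gamma(\nu+\tfrac3{16})\gamma(\nu+\tfrac5{16})\big|^2,$$
$$Y_\epsilon(\nu):=Y(\nu)\,\frac{\epsilon\gamma(\frac38)}{r(\epsilon)}\left|\frac{\gamma(\nu+\frac\epsilon2)\gamma(\nu+\frac{11}{16})}{\gamma(\nu)\gamma(\nu+\frac\epsilon2+\frac{11}{16})}\right|^2 .$$

**Theorem 2.4.** *Let $h_{\epsilon,t}(z):=t|z|^{\epsilon-15/8}|1-z|^{-5/8}$, where $t>0$ and $0<\epsilon<\frac58$. Then*
$$Z_n(h_{\epsilon,t})=\frac1{n!}\int_{\mathbb L_+^n}\prod_{i<j}|R_\epsilon(\nu_i-\nu_j)R_\epsilon(\nu_i+\nu_j)|^2\prod_j\frac{t^2Y_\epsilon(\nu_j)}{\epsilon}\,d\nu_j.\tag{2.1}$$

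The proof is in §4.2.

### 2.4 A slowly varying field on the cylinder

In the coordinate $\ln z$, the field $h_{\epsilon,t}$ decays slowly along a half-cylinder. Put $\mathsf S(\rho):=-\int_0^\rho\ln(1-e^{-s})\,ds$. Let $\Omega$ be the Fourier multiplier on $L^2(\mathbb R\times\mathbb Z,dk)$ with symbol
$$\Omega(\tau,\phi):=\frac{\cosh\tau-\cosh(\tau/4)}{\cosh\tau-\cos\phi}\in[0,1],$$
where $(\tau,\phi)$ is dual to $(p,m)$. The next result is proved in §4.3.

**Theorem 2.5.** *For every $t>0$,*
$$\lim_{\epsilon\to0}8\pi\epsilon\ln Z(h_{\epsilon,t})=\mathcal Y(t):=\sup_{0\le\rho\in L^1\cap L^2}\Big\{\int\big(\rho\ln(t^2Y)+\mathsf S(\rho)\big)dk-\tfrac12(\rho,\Omega\rho)\Big\}.$$

## 3. Proof sketch and main ideas

The two sides of Theorem 2.3 satisfy the same differential equations and have the same leading singularities. We show that these properties force equality.

Next, $Z_n$ is an inner product between $\prod h(z_i)$ and the Coulomb-gas integral. We compute it with a transform whose kernel contains $|\Delta(z)|^{5/4}$. Since $\frac34+\frac54=2$, the Vandermonde duality removes the variables one at a time, and both transforms turn out to be products of Gamma functions. A regulator is needed for the Coulomb gas. Removing it forces the $2n$ spectral variables into pairs $\pm\nu_j$, which gives (2.1).

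For small $\epsilon$, the integrand in (2.1) is a Cauchy determinant times a mean-field interaction, so large deviations give Theorem 2.5. As $t\to\infty$, the set $\mathbb R\times\mathbb Z$ rescales to $\mathbb R^2$. The level curves of the limiting optimizer are ellipses whose axes satisfy a hypergeometric equation. Gauss's connection formula then produces $\Gamma_*$. Finally, correlation inequalities carry the answer back to a constant field on $\mathbb Z^2$.

## 4. Proofs

### 4.1 The Coulomb-gas representation

Split the points $z$ into two groups of $n$. Cauchy's determinant formula, applied to each group, bounds the integrand of $I_n$ by a finite sum of terms
$$C\prod_k|y_k-z_{a(k)}|^{-3/2}|y_k-z_{b(k)}|^{-3/2}.\tag{4.1}$$
Here $a$ and $b$ enumerate the two groups, and $C$ depends only on the distances within each group. Thus $I_n$ converges. Let
$$\mathcal L_i^\theta:=\partial_i^2+\theta\sum_{j\ne i}\frac{\partial_i-\partial_j}{z_i-z_j}.$$

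**Lemma 4.1.** *On the set of distinct points, $I_n$ and $|\Delta|^{-3/4}S_n$ are annihilated, as distributions, by each $\mathcal L^{3/4}_i$ and its conjugate.*

*Proof.* Both functions are real, so the conjugate equations follow from the others.

For $\omega=|\Delta(y)|^{4\theta}\prod|y_k-z_j|^{-2\theta}$, partial fractions give
$$\mathcal L^\theta_i\omega=-\theta\sum_k\partial_{y_k}\frac{\omega}{y_k-z_i}.$$
Insert a smooth cutoff $\prod_k\chi(y_k/R)$, with $\chi=1$ near $0$ and $R$ large. For small negative $\theta$, all derivatives involved are locally integrable, so we may integrate by parts. The resulting identity, tested in $z$, continues analytically to $\operatorname{Re}\theta<1$ by the analogue of (4.1). At $\theta=\frac34$ the cutoff error tends to zero as $R\to\infty$. This treats $I_n$.

For $S_n$, put $u_j=1/(z_i-z_j)$. The required equation is equivalent to
$$\tfrac43\partial_i^2S_n-\sum_{j\neq i} u_j\partial_jS_n-\tfrac1{16}\sum_{j\neq i} u_j^2S_n=0.$$
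Let $\mathbb E$ average over $\eta$ with the weights in (1.1). We may fix $\eta_i=1$. The other signs then sum to $-1$, and their weight is proportional to $\prod_{j<k}|u_j-u_k|^{\eta_j\eta_k/2}$. With $U=\sum\eta_ju_j$ and $V=\sum\eta_ju_j^2$, differentiation shows that the left side equals
$$-\tfrac1{48}S_n\big(\mathbb EU^2+(\mathbb EU)^2+2\,\mathbb EV\big)=-\tfrac1{24}S_n\,\mathbb E\Big[\big(\textstyle\sum\xi_ju_j\big)^2+\sum\xi_ju_j^2\Big].$$
Here $\xi=(\eta+\eta')/2$, with $\eta'$ an independent copy of $\eta$.

Condition on $\eta-\eta'$. This fixes the union of $I=\{\xi=1\}$ and $J=\{\xi=-1\}$, and $|J|=|I|+1$. The conditional weight is proportional to $w(I)=|\Delta(u_I)\Delta(u_J)|^2$. Expanding at infinity shows that the bracket is twice the sum of the residues $c_a$, $a\in I$, of
$$R_I(x)=\prod_{j\in J}(x-u_j)\Big/\prod_{j\in I}(x-u_j).$$
Now $w(I)c_a=w(I\setminus a)/\overline{c_a}$, and $1/c_a$ is the residue of $1/R_{I\setminus a}$ at $u_a$. For fixed $I'=I\setminus a$, these residues sum to zero because $1/R_{I'}=O(x^{-3})$. ∎

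#### Proof of Theorem 2.3

We use induction on $n$, in the spirit of the uniqueness argument of [FK]. Put $F=I_n-\gamma(\frac14)^{2n}|\Delta|^{-3/4}S_n$ and $w=z_2-z_1$.

Use (4.1) with $z_1,z_2$ in different groups. It shows that the part of $I_n$ of order $|w|^{-1}$ comes from exactly one $y_k$ at distance $O(|w|)$ from $z_1$. Rescaling that variable and using $\int|y|^{-3/2}|1-y|^{-3/2}d^2y=\pi\gamma(\frac14)^2$, we get
$$|w|I_n\to\gamma(\tfrac14)^2\prod_{j>2}|z_1-z_j|^{-3/2}I_{n-1}(z_3,\dots,z_{2n}).$$
Also $|w|^{1/4}S_n\to S_{n-1}$. By induction, $|w|F\to0$.

Let $s_{ij}$ denote transpositions, and let $D_i=\partial_i+\frac34\sum_{j\neq i}(z_i-z_j)^{-1}(1-s_{ij})$ be the commuting Dunkl operators. Since $F$ is symmetric, Lemma 4.1 says that $D_i^2F=0$. So $\psi(P)=P(D)F$ is defined for $P\in\mathbb C[\xi]/(\xi_1^2,\dots,\xi_{2n}^2)$, and
$$\partial_i\psi(P)=\psi(\xi_iP)+\frac34\sum_{j\ne i}\frac{\psi(s_{ij}P)-\psi(P)}{z_i-z_j}.$$
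This is a flat Knizhnik–Zamolodchikov system. Its residues are semisimple, with eigenvalues $0$ and $-\frac32$. The conjugate system holds as well.

Hence, locally, $F=\sum f_a\overline{g_a}$ with finitely many holomorphic $f_a,g_a$. Near a generic point of $\{w=0\}$, each of these functions is a holomorphic function plus $w^{-3/2}$ times another. Since $F$ is single-valued, $F=F_0+|w|^{-3}F_1$ there, with $F_0,F_1$ real analytic. Both terms satisfy the equations.

The most singular part of $\mathcal L_1^{3/4}$ is $\partial_w^2+\frac3{2w}\partial_w$, whose exponents are $0$ and $-\frac12$. The same holds in $\bar w$. So a nonzero second term would begin with a nonzero multiple of $|w|^{-1}$, which we have excluded. Thus $F$ is real analytic near generic points of all the diagonals.

Take a representation $\sum f_a\overline{g_a}$ of minimal length. Freezing the antiholomorphic variables shows that every branch of $f_a$ extends holomorphically across these points. The $f_a$ therefore have trivial monodromy, and they are entire by Hartogs' theorem. But they are homogeneous of degree $n(1-3n)/4<0$, so they vanish. ∎

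### 4.2 The Mellin–Barnes formula

#### 4.2.1 An integral transform

For tuples $x,y$ of nonzero complex numbers, put
$$s(x,y):=\prod_{i,j}\frac{|x_i-y_j|^2}{|x_iy_j|},\qquad s(x):=\prod_{i<j}s(x_i,x_j),\qquad[x]^\lambda:=\prod_i[x_i]^\lambda .$$
On $N$-tuples we use the measure $dx=\frac1{N!}\prod d^2x_i/(\pi|x_i|^2)$, and $\int_N$ indicates the number of variables. The following is the duality of [BF, FL]. Because we need it for weights, we give a proof in §A.1.

**Lemma 4.2.** *Let $t_1,\dots,t_{k+l}$ be distinct and nonzero, and let $c_j\in(0,1)$. Put $d=\frac12(\sum c_j-k+1)$ and*
$$J_k(c,\lambda):=\int_k[y]^\lambda s(y)\prod_js(y,t_j)^{-c_j}dy.$$
*If $|\Re\lambda|<\min(d,1-d)$, then, with both integrals absolutely convergent,*
$$J_k(c,\lambda)=\frac{\gamma(\lambda+d)}{\gamma(\lambda+1-d)}\prod_j\gamma(1-c_j)\ [t]^\lambda\prod_{i<j}s(t_i,t_j)^{1-c_i-c_j}\ J_l(1-c,-\lambda).$$

For $0<\theta<1$, define
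$$K_\theta^u(x,y):=[x]^u[y]^{-u}\Big(\frac{s(x)s(y)}{s(x,y)}\Big)^\theta,\qquad q_\theta(\lambda):=\frac{\gamma(1-\theta)\gamma(\lambda+\theta/2)}{\gamma(\lambda+1-\theta/2)}=q_\theta(-\lambda).$$
For a tuple $\lambda$ of $N$ weights, set $\Phi^\theta_\varnothing=1$ and
$$\Phi^\theta_\lambda(x):=\int_{N-1}K_\theta^{\lambda_N}(x,w)\,\Phi^\theta_{\lambda_1,\dots,\lambda_{N-1}}(w)\,dw.\tag{4.2}$$
Adding $c$ to every $\lambda_j$ multiplies this function by $[x]^c$. Let $\mathcal T_\theta$ be the set where $\max|\Re\lambda_i-\Re\lambda_j|<\theta$.

In the next two lemmas, proved in §A.2 and §A.3, we fix $0<\beta<\frac12$ and put $\alpha=1-\beta$, $\Phi=\Phi^\alpha$ and $r(\lambda)=\gamma(\lambda+\beta)/\gamma(\lambda)$.

**Lemma 4.3.** *On $\mathcal T_\theta$, the iterated integral (4.2) converges absolutely, is locally bounded in $x$, and is holomorphic in $\lambda$. The functions $\Phi^\alpha_\lambda$ and $\Phi^\beta_\lambda$ are symmetric in $\lambda$, and on $\mathcal T_\beta$ they are nonzero multiples of each other. If $\lambda\in\mathcal T_\beta$, $\theta\in\{\alpha,\beta\}$ and $|\Re(\lambda_j-u)|<\theta/2$ for all $j$, then*
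$$\int_NK_\theta^u(x,y)\Phi_\lambda(y)\,dy=\prod_jq_\theta(\lambda_j-u)\,\Phi_\lambda(x).\tag{4.3}$$

Call a symmetric function $f$ *admissible* if $\int|f|\Phi_0<\infty$, and put $\hat f(\lambda)=\int f\Phi_\lambda$. Let $\mu(\lambda)=\prod_{i\ne j}r(\lambda_i-\lambda_j)$, which is nonnegative on $\mathbb L^N$.

**Lemma 4.4.** *An admissible function is determined by its transform on $\mathbb L^N$. There is $c_N>0$ such that, for admissible $f,g$ with $f\in L^2$ and $\hat g\in L^2(\mu)$, we have $g\in L^2$ and*
$$\int fg\,dx=c_N\int_{\mathbb L^N}\hat f(-\lambda)\hat g(\lambda)\mu(\lambda)\,d\lambda.$$

All interchanges of integrals in the next subsection have the same justification. Replacing each weight by its real part $\Re$ makes the integrands positive, and the same calculation gives a finite answer by Tonelli's theorem. This also proves admissibility.

#### 4.2.2 Two explicit transforms

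For the rest of §4, $\beta=\frac38$ and $\alpha=\frac58$. Note that $q_\alpha(\lambda-\frac\alpha2)=\gamma(\beta)/r(\lambda)$.

**Lemma 4.5.** *For $0<\epsilon<\alpha$, the function $W(z)=\prod|z_i|^\epsilon|1-z_i|^{-\alpha}$ is admissible and square integrable, and*
$$\hat W(\lambda)=\prod_jq_{\alpha/2}\big(\lambda_j+\tfrac\epsilon2-\tfrac\alpha4\big)\prod_{i<j}\frac{\gamma(\beta)}{r(\lambda_i+\lambda_j+\epsilon)}.$$

*Proof.* Square integrability is clear. Put $\theta=\alpha/2$. We claim that for a $(2N-1)$-tuple $t$ and $|\Re u|<\theta/2$,
$$\int_N[y]^us(y)^{2\theta}s(y,t)^{-\theta}dy=q_\theta(u)[t]^u\int_{N-1}[y]^{-u}s(y)^{2\theta}s(y,t)^{-\theta}dy.\tag{4.4}$$
Write $t=(x,w)$, with $N$ and $N-1$ entries. The claim is then the kernel identity $K^0_\theta K^u_\theta=q_\theta(u)K^u_\theta K^0_\theta$. Apply Lemmas 4.3 and 4.4 with $\theta$ in place of $\beta$. By (4.3), the two kernels act identically on each $\Phi^\theta_\nu$ with $\nu\in\mathbb L^{N-1}$. So they agree almost everywhere.

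By the bound (A.1) and $4\theta<2$, both sides of (4.4) are continuous wherever $x$ and $w$ each have distinct entries. We may therefore take $t=(w,1,w)$.

Now let $V_N(\lambda)=\int s(z,1)^{-\theta}\Phi_\lambda(z)\,dz$, where the $\Re\lambda_j$ are equal and lie in $(-\theta/2,\theta/2)$. Insert (4.2), apply (4.4) to the $z$ integral, and apply (4.3) to the $w$ integral. This gives
$$V_N=q_\theta(\lambda_N)\prod_{j<N}q_\alpha(\lambda_j+\lambda_N)\,V_{N-1}.$$
Since $W=[z]^{\epsilon/2-\alpha/4}s(z,1)^{-\theta}$, the lemma follows. ∎

For a $2n$-tuple $z$ and $0\le u<\beta/2$, put
$$\Psi_u(z):=[z]^{-u}s(z)^\beta\int_n[y]^{2u}s(y)^{4\beta}s(y,z)^{-2\beta}dy.$$
Counting powers of $|y_k|$ and $|z_j|$ in Theorem 2.3 gives
$$Z_n(h_{\epsilon,t})=\big(\pi t/\gamma(\tfrac14)\big)^{2n}\int W\,\Psi_{1/8}\,dz.\tag{4.5}$$
For $L>0$ and $0<\delta<\alpha$, define $\Psi_u^{L,\delta}$ by inserting $\prod_k|y_k/L|^{2\delta}|1-y_k/L|^{-2\alpha}$ into the $y$ integral.

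**Lemma 4.6.** *The function $\Psi_u^{L,\delta}$ is admissible. Its transform is*
$$C_nL^{\sum(\lambda_j+\lambda_j')}\prod_jq_\beta(\lambda_j-u)\prod_{i<j}\frac1{r(\lambda_i+\lambda_j+\delta)},$$
*where $C_n$ depends only on $n$.*

*Proof.* Let $b=2u+\delta-\alpha/2$, and define
$$E_{2n}(z)=s(z)^\beta\int_n[y]^bs(y)^{4\beta}s(y,1)^{-\alpha}s(y,z)^{-2\beta}dy,$$
$$E_{2n+1}(z)=s(z)^\beta s(z,1)^{-\beta}\int_n[y]^bs(y)^{4\beta}s(y,1)^{3\beta-1}s(y,z)^{-2\beta}dy.$$
Then $\Psi_u^{L,\delta}(z)=[z/L]^{-u}E_{2n}(z/L)$. We compute $\hat E_N(\lambda)$ when all $\Re\lambda_j=-u$.

Insert (4.2). The $z$ integral contains $s(z)^{\alpha+\beta}=s(z)$, and Lemma 4.2 applies with $d=\beta/2$. It produces a constant multiple of $q_\beta(\lambda_N)$ and the factor
$$[y]^{\lambda_N}[w]^{\lambda_N}s(y)^{1-4\beta}s(w)^{1-2\alpha}s(y,w)^{-\beta}\int[v]^{-\lambda_N}s(v)s(v,y)^{2\beta-1}s(v,w)^{-\beta}dv.$$
If $N=2n$, then $v$ has $n-1$ entries. If $N=2n+1$, it has $n$ entries, and there is an extra factor $s(y,1)^{1-3\beta}s(v,1)^{-\alpha}$.

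The $y$ integral now contains $s(y)$ to the first power. Lemma 4.2 applies again, with $d=\frac12$ and weight $\zeta=b+\lambda_N$. It produces a constant times
$$[v]^\zeta[w]^\zeta s(v)^{4\beta-1}s(w)^{1-2\beta}s(v,w)^\beta\int_{N-1}[x]^{-\zeta}s(x)s(x,v)^{-2\beta}s(x,w)^{-\alpha}dx.$$
If $N$ is even, there is an extra factor $s(v,1)^{3\beta-1}s(x,1)^{-\beta}$.

The factors $s(v,w)$ cancel. In both cases, integrating over $v$ leaves $E_{N-1}(x)K_\alpha^{-\zeta}(x,w)\Phi_{\lambda_1,\dots,\lambda_{N-1}}(w)$. By (4.3),
$$\hat E_N=\mathrm{const}_N\cdot q_\beta(\lambda_N)\prod_{j<N}q_\alpha(\lambda_j+\lambda_N+b)\,\hat E_{N-1}.$$
Iterate this relation, shift the weights by $-u$, and rescale by $L$. ∎

#### 4.2.3 Proof of Theorem 2.4

*Step 1: bounds.* Write $\langle\lambda\rangle=1+|\lambda|$ and $\varrho_{ij}=\langle\lambda_i-\lambda_j\rangle/\langle\lambda_i+\lambda_j\rangle$. If the pair $\{i,j\}$ minimizes $\langle\lambda_i+\lambda_j\rangle$ up to a constant factor, the triangle inequality gives $\varrho_{il}\varrho_{jl}\le C$ for every other $l$. Removing such pairs in turn,
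$$\prod_{i<j}\varrho_{ij}\le C\sum_{\text{pairings}}\ \prod_{\text{pairs}}\varrho_{ij}.\tag{4.6}$$
Moreover, $\varrho_{12}^{3/2}\langle\lambda_1\rangle^{-a}\langle\lambda_2\rangle^{-a}$ is integrable on $\mathbb L^2$ when $a>2$.

By Stirling's formula, $\mu|\hat\Psi_u^{L,\delta}|^2\le C\prod\varrho_{ij}^{3/2}\prod\langle\lambda_j\rangle^{-5/2}$. So Lemma 4.4 applies to $W$ and $\Psi^{L,\delta}_u$. Schur's identity
$$\prod_{i<j}\frac{\lambda_i-\lambda_j}{\lambda_i+\lambda_j+\delta}=\operatorname{Pf}\Big[\frac{\lambda_i-\lambda_j}{\lambda_i+\lambda_j+\delta}\Big]$$
lets us write the spectral integrand as this Pfaffian times $L^{\sum(\lambda_j+\lambda_j')}G_\delta(\lambda)$.

The function $G_\delta$ is antisymmetric. The explicit formulas show that it is holomorphic for $|\Re\lambda_j|\le\eta$, where $\eta\in(0,\frac14)$ depends only on $\epsilon$ and $u$. Uniformly for small $\delta\ge0$,
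$$|G_\delta|\le C\prod_{i<j}\varrho_{ij}^{1/2}\prod_j\langle\lambda_j\rangle^{-21/8}.$$

*Step 2: the spectral limit.* Take $L=e^T$ and $\delta=T^{-2}$, and let $T\to\infty$ through the integers. By antisymmetry, the Pfaffian may be replaced by
$$(2n-1)!!\prod_k\frac{\lambda_{2k-1}-\lambda_{2k}}{\lambda_{2k-1}+\lambda_{2k}+\delta}.$$
Shift each $\lambda_{2k}$ to $\Re\lambda_{2k}=-\eta$. The only pole crossed is at $\lambda_{2k}=-\lambda_{2k-1}-\delta$.

By (4.6) and Hölder's inequality, all the resulting integrals converge uniformly in $\delta$. A pair at which a residue is taken contributes the integrable bound $\langle\lambda_{2k-1}\rangle^{-15/4}$. Terms with fewer than $n$ residues are $O(L^{-2\eta})$, while $L^{-2\delta}\to1$.

The limit is therefore an integral over $\lambda=(\nu_1,-\nu_1,\dots,\nu_n,-\nu_n)$. Up to a constant depending only on $n$, its integrand is
$$\prod_{i<j}|R_\epsilon(\nu_i-\nu_j)R_\epsilon(\nu_i+\nu_j)|^2\prod_j\frac{|r(2\nu_j)q_{\alpha/2}(\nu_j+\frac\epsilon2-\frac\alpha4)|^2}{r(\epsilon)}q_\beta(\nu_j+u)q_\beta(\nu_j-u).$$
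Use the duplication formula $\gamma(2\lambda)=2^{2\lambda+2\lambda'-1}\gamma(\lambda)\gamma(\lambda+\frac12)$ and $|\gamma(\nu+\frac12)|=1$. They identify the one-variable factor with an absolute constant times $Y_\epsilon/\epsilon$, where $\frac1{16}$ and $\frac5{16}$ are replaced by $\frac3{16}\mp u$.

*Step 3: the spatial limit.* By Step 2 and Fatou's lemma, $\int W\Psi_u<\infty$. Divide the $(z,y)$ space into cells by fixing the integer parts of all $\ln|z_j|$ and $\ln|y_k|$. On each fixed cell, the regulator tends uniformly to $1$.

For any cell, group the occupied annuli, together with those touching $1$ or $L$, into maximal runs of adjacent annuli. Factors linking different runs are constant on the cell, up to bounded multiples. For large $T$, the points $1$ and $L$ lie in different runs. The regulator is bounded except in the run containing $L$.

Up to dilation, that run has finitely many possible types. Each type has a finite regulated integral, because $\int W\Psi_u^{L,\delta}<\infty$. So the regulated integral over any cell is at most $C$ times the unregulated one. Dominated convergence over the cells gives $\int W\Psi_u^{L,\delta}\to\int W\Psi_u$.

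*Step 4: the constant.* By (4.5), we have proved (2.1) up to a factor $a_n$ on the right, independent of $\epsilon$ and $t$.

The Gaussian inequality gives
$$Z_n\le Z_1^n/n!.\tag{4.7}$$
By GKS, $S_n$ is at least the product of two-point functions along any pairing. Apply this to configurations in which $\ln|z|$ varies by at most $R$ within pairs, and by more than $R$ between pairs. Let $\epsilon\to0$ and then $R\to\infty$. Together with (4.7), this shows that $n!\,\epsilon^nZ_n\to(\lim\epsilon Z_1)^n$.

The right side of (2.1) has the same property, by dominated convergence and (4.8) below. Hence $a_n=a_1^n$.

For $n=1$, Steps 2 and 3 give the identity for all $u$, with the same $a_1$. Multiplying by $\epsilon$ and letting $\epsilon\to0$, it reads
$$\frac{\pi^2}{\gamma(\frac14)^2}\int_2[z]^{-u}s(z)^\beta s(z,1)^{-2\beta}dz=a_1A\int_{\mathbb L_+}\big|\gamma(\nu+\tfrac3{16}-u)\gamma(\nu+\tfrac3{16})\gamma(\nu+\tfrac3{16}+u)\big|^2d\nu .$$
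Multiply by $\frac3{16}-u$ and let $u\uparrow\frac3{16}$. On the left, the pole comes from one variable tending to $0$. The limit is $\pi^2q_{2\beta}(0)/\gamma(\frac14)^2=\pi^2\gamma(\frac38)^2/\gamma(\frac14)$. On the right, the pole comes from $\nu=0$, and the limit is $\frac14a_1A\gamma(\frac3{16})^2\gamma(\frac38)^2$. Thus $a_1=1$. ∎

### 4.3 The variational formula

#### Proof of Theorem 2.5

Malmstén's integral for $\ln\Gamma$ gives, for $\nu\neq0$,
$$\ln|R_\epsilon(\nu)|=-\int_0^\infty\cos(p\tau)e^{-|m|\tau}\frac{(1-e^{-2\epsilon\tau})(1-e^{-2\beta\tau})(1-e^{-2(\alpha-\epsilon)\tau})}{\tau(1-e^{-2\tau})}d\tau.$$
For $m=0$, subtract $\frac12\ln\frac{p^2}{p^2+4\epsilon^2}=-\int_0^\infty\cos(p\tau)(1-e^{-2\epsilon\tau})\frac{d\tau}\tau$. We find, uniformly in $k$,
$$|R_\epsilon|^2=\Big(\frac{p^2}{p^2+4\epsilon^2}\Big)^{1_{m=0}}e^{4\pi\epsilon\mathcal K(k)+o(\epsilon)},\tag{4.8}$$
where
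$$\mathcal K(k)=\frac1\pi\int_0^\infty\cos(p\tau)\Big(1_{m=0}-\frac{2\sinh\alpha\tau\sinh\beta\tau}{\sinh\tau}e^{-|m|\tau}\Big)d\tau .$$
The kernel $\mathcal K$ is bounded and continuous, and its Fourier transform is $1-\Omega\ge0$. The same calculation gives $Y_\epsilon=(1+O(\epsilon))\,Y\cdot(p^2/(p^2+\epsilon^2))^{1_{m=0}}$.

By (4.7), only the terms with $n\le C/\epsilon$ matter. Put $\mathsf M=4\pi\epsilon\sum_j(\delta_{k_j}+\delta_{-k_j})$ and
$$\mathcal C(k,k')=\frac{1_{m=m'}}{2\pi(2\epsilon+i(p-p'))}.$$
By Cauchy's determinant formula, the integrand of (2.1), with respect to $\prod dk_j$, is
$$\det[\mathcal C(k_i,k_j)]\prod_jt^2Y(k_j)\cdot\exp\Big(\frac{(\mathsf M,\mathcal K*\mathsf M)+o(1)}{16\pi\epsilon}\Big)\cdot\Theta .$$
Here $\Theta\le1$ collects the remaining rational factors on the line $m=0$. If all points on that line have $p\ge p_0>0$, then $\Theta$ is bounded below independently of $\epsilon$. For the lower bound we impose this restriction, and let $p_0\to0$ at the end.

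The operator $\mathcal C$ is the Fourier multiplier $e^{-2\epsilon\tau}1_{\tau>0}$, up to the sign of $\tau$. Let $g\ge0$ be bounded, integrable and supported in $\mathbb L_+$. Continuity of translation in $L^2$ gives $\epsilon\|[g,\mathcal C]\|_{HS}^2\to0$. Hence $4\pi\epsilon\operatorname{Tr}(\sqrt g\,\mathcal C\sqrt g)^j\to\int g^j/j$ for each $j\geq1$. Approximating $\ln(1+x)/x$ by polynomials,
$$4\pi\epsilon\ln\det(1+\sqrt g\,\mathcal C\sqrt g)\to\int\ell(g)\,dk,\qquad\ell(x):=\int_0^x\frac{\ln(1+s)}s\,ds.$$
So, under the determinantal weights and at speed $1/(8\pi\epsilon)$, the measure $\mathsf M$ has limiting log-Laplace functional $\int_{\mathbb L}\ell(t^2Ye^f)\,dk$ for even $f\in C_b$. Its Legendre transform is
$$\mathcal I(\rho\,dk)=\int\big(\tfrac12\rho^2-\mathsf S(\rho)-\rho\ln(t^2Y)\big)dk,$$
and is infinite on measures that are not absolutely continuous.

Hadamard's inequality bounds the determinant by $(4\pi\epsilon)^{-n}$. This justifies the truncation in $n$ for the determinantal weights. It also gives exponential tightness, because $Y$ times any power of $\ln(e+|k|)$ is integrable.

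The large deviation upper bound [DZ, Theorem 4.5.3] and Varadhan's lemma now bound $\limsup 8\pi\epsilon\ln Z$ by
$$\sup_\rho\big\{\tfrac12(\rho,\mathcal K*\rho)-\mathcal I(\rho)\big\}=\mathcal Y(t).$$
This functional is concave, so restricting to even $\rho$ does not change the supremum.

For the lower bound, positive definiteness gives $(\mathsf M,\mathcal K*\mathsf M)\ge2(\mathsf M,\mathcal K*\rho)-(\rho,\mathcal K*\rho)$. Apply the log-Laplace limit with $f=\mathcal K*\rho$, and use $\int\ell(t^2Ye^f)\ge(\rho,f)-\mathcal I(\rho)$. ∎

### 4.4 Large fields

#### 4.4.1 Asymptotics of the variational problem

On $\mathbb R^2$, put $U(v)=-\frac{15}4\ln|v|$ and $\Omega_0=\frac{15}{16}\tau^2/(\tau^2+\phi^2)$. Then $\Omega/\Omega_0\to1$ at the origin. The next lemma, proved in §A.4, supplies the limiting optimizer.

**Lemma 4.7.** *There are a positive measure $\rho_*$ on $\mathbb R^2$ of mass $\pi\Gamma_*$ and a continuous $F\ge0$ of logarithmic growth such that $\Omega_0\rho_*=F+U$. The absolutely continuous part of $\rho_*$ has density $\rho_0=-\ln(1-e^{-F})$, which is $O(|v|^{-15/4})$ at infinity. The singular part is carried by a segment on which $F=0$. Also, $\int|U|\,d\rho_*<\infty$.*

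**Lemma 4.8.** *Let $\Lambda=2(At^2)^{4/15}$. Then $\mathcal Y(t)\sim\frac{15}8\pi\Gamma_*\Lambda^2$ as $t\to\infty$.*

*Proof.* The difference $\ln(t^2Y(k))-U(k/\Lambda)$ is independent of $t$ and tends to $0$ as $|k|\to\infty$. Choose a radial Schwartz probability density $\chi$ whose Fourier transform is nonnegative and compactly supported. Write $\chi_a$ for its dilate to scale $a$.

The Fourier integral $\mathcal E=(\rho_*,\Omega_0\rho_*)$ is finite and equals $\int(F+U)\,d\rho_*$. To see this, pair $\Omega_0\rho_*=F+U$ with $\chi_a*\rho_*$ and let $a\to0$, using Fatou's lemma and then dominated convergence.

We have $\sup_\rho(\mathsf S(\rho)-\rho F)=\operatorname{Li}_2(e^{-F})$, attained at $\rho_0$. Therefore
$$J:=\int U\,d\rho_*+\int\mathsf S(\rho_0)-\tfrac12\mathcal E=\int\operatorname{Li}_2(e^{-F})+\tfrac12\mathcal E.$$

*Lower bound.* For $x\in\mathbb R$, use the trial density $\rho(k)=(\chi_a*\rho_*)(e^xk/\Lambda)$. Let $t\to\infty$, using Riemann sums for the local terms and Poisson summation for the quadratic term. Then let $a\to0$. This gives
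$$\liminf\Lambda^{-2}\mathcal Y(t)\ge e^{-2x}\big(J+\tfrac{15}4x\,\pi\Gamma_*\big).\tag{4.9}$$

*Upper bound.* Fix $\eta\in(0,1)$. Choose $a$ so large that the Fourier support of $\chi_a$ lies in the unit disk and $\Omega\ge(1-\eta)\Omega_0$ on it. Put $\Lambda'=e^\eta\Lambda$, $\tilde F=\chi_a*F(\cdot/\Lambda')$ and $\tilde U=\chi_a*U(\cdot/\Lambda')$. Then
$$\ln(t^2Y)\le\tilde U-3\eta+b,$$
where $b$ is bounded, compactly supported and independent of $t$. Every $\rho$ in the supremum satisfies
$$\int(\mathsf S(\rho)-\rho\tilde F)\,dk\le\Lambda'^2\int\operatorname{Li}_2(e^{-F}),$$
$$(\rho,\tilde F+\tilde U)\le\frac{1-\eta}2(\rho,\Omega\rho)+\frac{\Lambda'^2\mathcal E}{2(1-\eta)^2},$$
$$(\rho,b)\le3\eta\int\rho+\frac\eta2(\rho,\Omega\rho)+C_\eta.$$
The first inequality follows from the convexity of $F\mapsto\operatorname{Li}_2(e^{-F})$ and the identity $\int\chi_a(k-v)\,dk=1$. The second is Cauchy–Schwarz in Fourier space. For the third, split $b$ at the frequency $|\tau|=\tau_0$. The low-frequency part has supremum $O(\tau_0)$, and $\Omega$ is bounded below for $|\tau|\ge\tau_0$.

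Adding the three inequalities, and letting $t\to\infty$ and then $\eta\to0$, gives $\limsup\Lambda^{-2}\mathcal Y(t)\le J$. So the limit is $J$. The right side of (4.9) is therefore maximal at $x=0$, which forces $J=\frac{15}8\pi\Gamma_*$. ∎

#### 4.4.2 Proof of Theorems 2.1 and 2.2

Let $f(H)=\int_0^HM(s)\,ds$. For finitely supported fields $H_x\ge0$, interpolate along $\min(H_x,s)$ and apply GKS. This gives
$$\ln\langle e^{\sum H_x\sigma_x}\rangle\le\sum_xf(H_x).$$
Let $B$ be a lattice square of side $l$, and let $x\in B$. By GHS, $M(H)\le\langle\sigma_x\rangle_{H1_B}+\langle\sigma_x\rangle_{H1_{B^c}}$. The last term is at most $C\operatorname{dist}(x,B^c)^{-1/8}$. Summing over $x$ and integrating in $H$,
$$\ln\langle e^{H\sum_B\sigma_x}\rangle\ge|B|f(H)-CHl^{15/8}.$$
By GKS, these lower bounds add over disjoint squares.

For a compactly supported step function $h\geq0$, put $H_x=C_\sigma^{-1}\delta^{15/8}h(\delta x)$. Then $\langle e^{\sum H_x\sigma_x}\rangle\to Z(h)$ as $\delta\to0$, with domination supplied by the Gaussian inequality. Taking $h=t1_{[0,1]^2}$, we obtain
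$$t^{16/15}\limsup_{H\downarrow0}\frac{f(H)}{(C_\sigma H)^{16/15}}-Ct\le\ln Z(h)\le t^{16/15}\liminf_{H\downarrow0}\frac{f(H)}{(C_\sigma H)^{16/15}}.$$
Letting $t\to\infty$ shows that the ratio has a finite limit $f_0$.

Now let $h$ be lower semicontinuous, with $h\ge h_j$ on disjoint squares $Q_j$. The same bounds and monotone convergence give
$$\sum_j\big(f_0|Q_j|h_j^{16/15}-Ch_j|Q_j|^{15/16}\big)\le\ln Z(h)\le f_0\int h^{16/15}.\tag{4.10}$$

Apply this to $h_{\epsilon,t}$, for which $\epsilon\int h_{\epsilon,t}^{16/15}\to\frac{15\pi}8t^{16/15}$. For the lower bound, tile each set $2^{-j}([-2,2]^2\setminus[-1,1]^2)$, $j\ge2$, by squares of side $2^{-j}/N$. The error terms sum to at most $C_Nt/\epsilon$. Let $\epsilon\to0$, then $t\to\infty$, and then $N\to\infty$. Theorem 2.5 yields
$$t^{-16/15}\mathcal Y(t)\to15\pi^2f_0.$$
By Lemma 4.8, this limit is $\frac{15}2\pi\Gamma_*A^{8/15}$. Hence $f_0=f_*$.

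Theorem 2.2 now follows from (4.10). Since $M$ is increasing, the relation $f(H)\sim f_*(C_\sigma H)^{16/15}$ can be differentiated. This proves Theorem 2.1. ∎

## References

[BDKK] N. Belousov, S. Derkachov, S. Kharchev, S. Khoroshkin. Baxter operators in Ruijsenaars hyperbolic system IV: coupling constant reflection. *Comm. Math. Phys.*, 2024.

[BF] P. Baseilhac, V. Fateev. Expectation values of local fields for a two-parameter family of integrable models and related perturbed conformal field theories. *Nucl. Phys. B* 532, 1998.

[BSS] N. Belousov, G. Sarkissian, V. Spiridonov. Complex rational Ruijsenaars model. The two-particle case. Preprint, 2025.

[C] S. Chatterjee. Exact calculations beyond charge neutrality in timelike Liouville field theory. arXiv preprint, January 2026.

[CGN1] F. Camia, C. Garban, C. Newman. The Ising magnetization exponent on $\mathbb Z^2$ is $1/15$. *Probab. Theory Related Fields* 160, 2014.

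[CGN2] F. Camia, C. Garban, C. Newman. Planar Ising magnetization field I and II. *Ann. Probab.* 43, 2015; *Ann. Inst. H. Poincaré Probab. Statist.* 52, 2016.

[CH] M. Caselle, M. Hasenbusch. Critical amplitudes and mass spectrum of the 2D Ising model in a magnetic field. arXiv:hep-th/9911216.

[CHI] D. Chelkak, C. Hongler, K. Izyurov. Conformal invariance of spin correlations in the planar Ising model. *Ann. of Math.* 181, 2015.

[CJN] F. Camia, J. Jiang, C. Newman. FK–Ising coupling applied to near-critical planar models. *Stochastic Process. Appl.* 130, 2020.

[D] J. Dubédat. Exact bosonization of the Ising model. arXiv:1112.4399.

[DF] V. Dotsenko, V. Fateev. Conformal algebra and multipoint correlation functions in 2D statistical models. *Nucl. Phys. B* 240, 1984.

[DZ] A. Dembo, O. Zeitouni. *Large Deviations Techniques and Applications*, 2nd ed. Springer, 1998.

[F] V. Fateev. The exact relations between the coupling constants and the masses of particles for the integrable perturbed conformal field theories. *Phys. Lett. B* 324, 1994.

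[FK] S. Flores, P. Kleban. A solution space for a system of null-state partial differential equations, Parts 1–2. *Comm. Math. Phys.* 333, 2015.

[FL] V. Fateev, A. Litvinov. Multipoint correlation functions in Liouville field theory and minimal Liouville gravity. *Theoret. Math. Phys.* 154, 2008.

[FLS] P. Fendley, F. Lesage, H. Saleur. Solving 1D plasmas and 2D boundary problems using Jack polynomials and functional relations. *J. Stat. Phys.* 79, 1995.

[HR] M. Hallnäs, S. Ruijsenaars. A recursive construction of joint eigenfunctions for the hyperbolic nonrelativistic Calogero–Moser Hamiltonians. *Int. Math. Res. Not.*, 2015.

[K] N. Kawanaka. A $q$-series identity involving Schur functions and related topics. *Osaka J. Math.* 36, 1999.

[M] I. G. Macdonald. *Symmetric Functions and Hall Polynomials*, 2nd ed. Oxford, 1995.

[MW] B. McCoy, T. T. Wu. *The Two-Dimensional Ising Model*. Harvard, 1973.

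[N] C. Newman. Gaussian correlation inequalities for ferromagnets. *Z. Wahrsch. Verw. Gebiete* 33, 1975.

[NS] N. Nekrasov, S. Shatashvili. Quantization of integrable systems and four dimensional gauge theories. arXiv:0908.4052.

[R] J. Rosenberg. A quick proof of Harish-Chandra's Plancherel theorem for spherical functions on a semisimple Lie group. *Proc. Amer. Math. Soc.* 63, 1977.

[RV] E. Rains, M. Vazirani. Vanishing integrals of Macdonald and Koornwinder polynomials. *Transform. Groups* 12, 2007.

[T] K. P. Tod. Scalar-flat Kähler and hyper-Kähler metrics from Painlevé-III. *Class. Quantum Grav.* 12, 1995.

[Z] A. B. Zamolodchikov. Integrals of motion and S-matrix of the (scaled) $T=T_c$ Ising model with magnetic field. *Int. J. Mod. Phys. A* 4, 1989.

## Appendix

### A.1 Proof of Lemma 4.2

By conjugating all the points, we may assume that $m=\lambda-\lambda'\ge0$. Put $t_0=0$ and $T(x)=\prod_{j\ge0}(x-t_j)$. Assign the weights $a_0=1-d-\lambda$, $a_j=c_j$ and $a_\infty=1-d+\lambda$, whose sum is $k+1$.

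Consider two subspaces of $\mathbb C^{k+l+2}$, with coordinates $u_0,\dots,u_{k+l},u_\infty$:
$$V=\{((P(t_j))_j,P_k):\deg P\le k\},\qquad V'=\{((Q(t_j)/T'(t_j))_j,-Q_l):\deg Q\le l\}.$$
Here $P_k$ and $Q_l$ are the top coefficients. By Lagrange interpolation, $V$ and $V'$ annihilate each other.

The factor $|\Delta(y)|^2$ is the Jacobian from roots to coefficients. Hence
$$J_k(c,\lambda)=(-1)^{km}\prod_{j\geq1}|t_j|^{kc_j}\,I,\qquad I:=\pi^{-k}\int_{P\text{ monic}}\prod_j[u_j]^{-a_j}dP.$$
The integral converges absolutely, since the coordinate hyperplanes of $\mathbb P(V)$ have normal crossings and every $\Re a_j<1$. Let $I'$ be the analogous integral for $V'$, with weights $1-a_j$.

Write the integrand as $(u_0\bar u_\infty)^m\prod|u_j|^{-2b_j}$, and express each power by a Gamma integral. With $S=\operatorname{diag}(s_j)$ and $s_\infty=1$, Gaussian integration on $V$ gives
$$I\prod_j\Gamma(b_j)=m!\int\frac{(\mathbb E_{V,S}\,u_0\bar u_\infty)^m}{\det(S|_V)}\prod_{j\ne\infty}s_j^{b_j-1}ds_j.$$
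The same formula holds for $I'$, with $\bar u_0u_\infty$ in place of $u_0\bar u_\infty$. The exponents are then $b_j'=1-b_j$, increased by $m$ when $j=0,\infty$.

The spaces $S^{1/2}V$ and $S^{-1/2}\overline{V'}$ are orthogonal complements, so their projections have opposite off-diagonal entries. This fact and the Cauchy–Binet formula give, respectively,
$$\mathbb E_{V,S}\,u_0\bar u_\infty=-s_0^{-1}\mathbb E_{V',S^{-1}}\,\bar u_0u_\infty,\qquad\det(S|_V)=|\Delta(0,t)|^2\det S\,\det(S^{-1}|_{V'}).$$
Substituting $s_j\mapsto1/s_j$, we obtain
$$I=(-1)^m|\Delta(0,t)|^{-2}\prod_j\frac{\Gamma(b_j')}{\Gamma(b_j)}\,I'.$$
The Gamma quotient is the constant in the lemma. Finally,
$$I'=(-1)^{m+lm}\prod_{j\geq0}[T'(t_j)]^{1-a_j}\prod_{j\geq1}|t_j|^{-l(1-c_j)}J_l(1-c,-\lambda).$$
Since $T'(0)=(-1)^{k+l}\prod_{j\geq1}t_j$, the signs cancel. Collecting powers gives the stated formula. ∎

### A.2 Proof of Lemma 4.3

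Let $\mathsf d$ be the minimum of $1$ and the distance on the cylinder $\mathbb C/2\pi i\mathbb Z$, in the coordinate $\ln x$. Then $s(a,b)\asymp\mathsf d(a,b)^2e^{|\ln|a/b||}$. Suppose that $x$ has at least as many entries as $y$, and let
$$D(\tau)=\#\{i:\ln|x_i|\le\tau\}-\#\{j:\ln|y_j|\le\tau\}.$$
Then, with the sum running over injections $\iota$,
$$K^0_\theta(x,y)\le C\exp\Big(\theta\int D(\tau)\big(D(\infty)-D(\tau)\big)d\tau\Big)\sum_{\iota}\prod_j\mathsf d(x_{\iota(j)},y_j)^{-2\theta}.\tag{A.1}$$
The exponential is just the product of the factors $e^{\pm\theta|\ln|a/b||}$. For the remaining factors, repeatedly remove a closest pair $(x_i,y_j)$. By the triangle inequality, its combined interaction with any third point is bounded.

Apply (A.1) to every kernel in (4.2). Integrating from the bottom level upwards, the singular factors have bounded integrals over products of unit annuli.

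To the left of all $\ln|x_i|$, the functions $D_l$ of the successive kernels sum to zero. The exponent per unit length is then $-\sum_l(\theta D_l^2+2D_l\Re\lambda_l)$. On $\mathcal T_\theta$ this is at most $-c<0$, unless no variable lies further left. The right side is similar. This proves convergence, local boundedness and holomorphy.

Let $\Lambda_\theta^u$ denote $K^u_\theta$ when it adds a variable, and $Q^u_\theta$ when it preserves the number of variables. Lemma 4.2, with $d=\theta/2$ and $d=\beta$ respectively, gives
$$Q_\theta^u\Lambda_{1-\theta}^v=q_\theta(v-u)\Lambda_{1-\theta}^vQ_\theta^u,\qquad\Lambda_\beta^u\Lambda_\alpha^v=\omega(v-u)\Lambda_\alpha^v\Lambda_\beta^u.$$
Here $\omega(\lambda)=\gamma(\alpha)^2\gamma(\lambda+\beta)/\gamma(\lambda+\alpha)$ is even, and it is finite and nonzero for $|\Re\lambda|<\beta$.

The first relation proves (4.3) for $\Phi^{1-\theta}$. The second gives, by induction,
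$$\Phi^\beta_\lambda=\prod_{i<j}\omega(\lambda_i-\lambda_j)\,\Phi^\alpha_{\lambda_N,\lambda_1,\dots,\lambda_{N-1}}.$$
By the induction hypothesis, the left side is symmetric in $\lambda_1,\dots,\lambda_{N-1}$, and the right side is symmetric in $\lambda_N,\lambda_1,\dots,\lambda_{N-2}$. This gives full symmetry when $N\ge3$. For $N=2$, substitute $w\mapsto x_1x_2/w$ in (4.2). Symmetry extends to $\mathcal T_\alpha$ by analyticity. ∎

### A.3 Proof of Lemma 4.4

As in Rosenberg's argument [R], we show that the spectral pairing is local, and then that it is a multiple of the usual one.

*Step 1: two kernel identities.* Let $P_\kappa$ be the Jack polynomials with parameter $1/\alpha$, and let $\mathsf p_j=\sum x_i^j$. Put $\ell_i=\kappa_i+\alpha(N-i)$. We use three facts from [M, Chapter VI].

- There is a differential operator $\mathcal D(\zeta)$, due to Sekiguchi, with eigenvalue $\prod_i(\kappa_i+c+\alpha(\frac{N+1}2-i)-\zeta)$ on $(x_1\cdots x_N)^cP_\kappa$.
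- We have $\prod(1-x_i/y_j)^{-\alpha}=\sum b_\kappa P_\kappa(x)P_\kappa(1/y)$. If $\kappa$ has exactly $k$ rows, then
$$\frac{b_\kappa}{b_{\kappa-1^k}}=\prod_{i\le k}\frac{\kappa_i-1+\alpha(k-i+1)}{\kappa_i+\alpha(k-i)}.$$
- The product $\mathsf p_1P_\kappa$ is a combination of Jack polynomials with one box added. If $\kappa$ has exactly $N-1$ rows, the coefficient for a box in row $N$ is
$$\prod_{i<N}\frac{(\ell_i-\alpha)(\ell_i-1+\alpha)}{\ell_i(\ell_i-1)}.$$

Let $D(\zeta)=s(x)^\alpha\mathcal D(\zeta)s(x)^{-\alpha}$, acting in $x$. When $y$ has $N$ and $N-1$ entries, respectively,
$$D(u+\tfrac\alpha2)K_\alpha^u=D(u+1-\tfrac\alpha2)K_\alpha^{u+\mathbf e},\qquad\alpha D(u)\,\mathsf p_1K_\alpha^u=D(u+1-\alpha)K_\alpha^{u+\mathbf e}.\tag{A.2}$$
To verify these, expand the holomorphic factor of the kernel. In the first identity, only $\kappa$ with $N$ rows survive on the left, and both sides have coefficient $b_{\kappa-1^N}\prod_{i\leq N}(\ell_i-1+\alpha)$. In the second, only the box in row $N$ survives, and both sides have coefficient $\alpha b_{\kappa-1^{N-1}}\prod_{i<N}(\ell_i-1+\alpha)$.

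Fix $y$ with distinct entries. On the set where the $x_i$ are distinct, the kernel is locally a smooth function times factors $|x_i-y_j|^{-2\alpha}$ in separate variables. Since $\alpha\notin\mathbb Z$, differentiating these creates no delta terms. So (A.2) holds there in the sense of distributions.

*Step 2: decay and a recurrence.* Apply the first identity to $\Phi_\lambda$, with $\lambda\in\mathbb L^N$ and $-\frac\alpha2<u<\frac{\alpha-1}2$. This interval is nonempty because $\alpha>\frac12$. By (4.3), the rational function $\zeta\mapsto D(\zeta)\Phi_\lambda/\prod(\lambda_j-\zeta)$ has period $1-\alpha$. It is therefore constant, so
$$D(\zeta)\Phi_\lambda=\prod_j(\lambda_j-\zeta)\,\Phi_\lambda.$$
By analyticity, this holds on $\mathcal T_\alpha$.

Call $f$ a test function if it is smooth, symmetric, and compactly supported among tuples of distinct nonzero points. Integration by parts shows that $\hat f$ then decays faster than any power, uniformly when $\Re\lambda$ ranges over a compact subset of $\mathcal T_\alpha$.

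The second identity in (A.2), together with symmetry, gives
$$D(\lambda_j)\mathsf p_1\Phi_\lambda=\prod_{i\ne j}(\lambda_i-\lambda_j-\beta)\,\Phi_{\lambda+\mathbf e_j}.$$
The commutator $[D(\zeta),\mathsf p_1]$ is a polynomial in $\zeta$ with leading term $(-\zeta)^{N-1}\mathsf p_1$. By Lagrange interpolation,
$$\mathsf p_1\Phi_\lambda=\sum_jA_j(\lambda)\Phi_{\lambda+\mathbf e_j},\qquad A_j(\lambda)=\prod_{i\ne j}\frac{\lambda_j-\lambda_i+\beta}{\lambda_j-\lambda_i}.$$

*Step 3: locality.* For test functions, put $B(f,g)=\int\hat f(\lambda)\hat g(-\lambda)\mu(\lambda)\,d\lambda$.

We have $r(\lambda+\mathbf e)=r(\lambda)(\lambda+\beta)/\lambda$, and $r$ has no poles for $-\beta<\Re\lambda<1$. So $\mu A_j$ is holomorphic for $-\frac12\le\Re\lambda_j\le0$, and its value at $\lambda-\mathbf e_j$ is $\mu(\lambda)A_j(-\lambda)$. Shifting contours gives $B(\mathsf p_1f,g)=B(f,\mathsf p_1g)$.

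The operator with eigenvalue $\sum\lambda_j^2$ is the Sutherland operator $\mathcal H=\sum(x_i\partial_i)^2+V(x)$, where $V$ is a multiplication operator. Clearly $B(\mathcal Hf,g)=B(f,\mathcal Hg)$. Since $[[\mathcal H,\mathsf p_1],\mathsf p_j]=2j\,\mathsf p_{j+1}$, multiplication by every $\mathsf p_j$ is symmetric for $B$. By conjugation, the same is true of $\bar{\mathsf p}_j$.

Polynomials in these functions are locally dense among smooth symmetric functions, and $B$ is continuous. Hence $B(f,g)=T(fg)$ for a real distribution $T$.

Now $T(g\mathcal Hf-f\mathcal Hg)=0$. Let $\chi=1$ near the support of $g$. Using the pairs $(x_i\chi,g)$ and $(\chi,x_ig)$ in local coordinates and subtracting, we get $\partial_iT=0$. So $T$ is a constant, which is positive because $B(f,f)>0$ for nonzero $f\geq0$.

*Step 4: extension.* We have shown that $f=c_N\int\hat f(-\lambda)\Phi_\lambda\,\mu\,d\lambda$ almost everywhere, for every test function $f$. Since $|\Phi_\lambda|\le\Phi_0$, we may integrate this against any admissible $g$. This proves uniqueness. It also shows that $g\in L^2$ when $\hat g\in L^2(\mu)$. Finally, approximate a general $f$ by test functions in both $L^2$ and $L^1(\Phi_0\,dx)$. ∎

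### A.4 Proof of Lemma 4.7

We look for elliptical level curves, as in the quadric ansatz of [T]. For $0<x<1$, put
$$b(x)=\frac{\Gamma(\frac43)\Gamma(\frac65)}{\Gamma(\frac8{15})}\,x(1-x)^{-4/15}\,{}_2F_1(\tfrac23,\tfrac45;2;x),\qquad a(x)=\tfrac{15}4(1-x)b'(x).$$
With $c^2=a^2-b^2$, the hypergeometric equation gives
$$a'=b\Big(\frac4{15(1-x)}+\frac1{4x}\Big),\qquad(c^2)'=\frac{ab}{2x}.\tag{A.3}$$
So $a$, $b$ and $c$ are positive and increasing, with $b(0)=0$ and $c(0)>0$.

Put $w=1-x$. As $w\to0$, Gauss's connection formula yields
$$a=w^{-4/15}+\tfrac18\Gamma_*w^{4/15}+O(w^{11/15}),\qquad b=w^{-4/15}-\tfrac18\Gamma_*w^{4/15}+O(w^{11/15}).$$
Hence $c(1)^2=\Gamma_*/2$.

Let $E_x$ be the ellipse with horizontal semiaxis $a(x)$ and vertical semiaxis $b(x)$. These ellipses grow from the segment $[-c(0),c(0)]$ to the whole plane. Set $F=-\ln(1-x)$ on $\partial E_x$, and $F=0$ on the segment.

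For $c=c(x)$, let $m_c$ be the uniform probability measure on $E_x$. For $c\le c(0)$, let it be the semicircle law on $[-c,c]$. Define
$$\rho_*=2\pi\int_0^{c(1)^2}m_c\,d(c^2).$$
Its mass is $\pi\Gamma_*$. By (A.3), its absolutely continuous part is $\int_0^11_{E_x}dx/x$, which equals $-\ln x$ on $\partial E_x$. The stated growth and integrability properties follow.

It remains to compute $\Omega_0\rho_*=\frac{15}{16}\partial_1^2\Delta^{-1}\rho_*$, where $\Delta$ now denotes the Laplacian. We use the classical potential of an ellipse. Inside $E_x$, we have $\partial_1^2\Delta^{-1}1_{E_x}=b/(a+b)$. Off the support of $m_c$, with $v$ regarded as a complex number,
$$\partial_1^2\Delta^{-1}m_c=\frac1{\pi c^2}\operatorname{Re}\Big(1-\frac v{\sqrt{v^2-c^2}}\Big)=\frac2\pi\frac{\partial}{\partial(c^2)}\ln\big|v+\sqrt{v^2-c^2}\big|.$$
For a semicircle law there is no additional term on the segment, since the tangential derivative of its potential is continuous.

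These formulas may be integrated in $c^2$. For the ellipses, the $L^2$ norms are integrable because $\int_0^1\sqrt{ab}\,dx/x<\infty$. For the semicircle laws, the norms in $L^1((1+|v|)^{-3}dv)$ are $O(1+|\ln c|)$.

On $\partial E_x$ we have $|v+\sqrt{v^2-c(x)^2}|=a+b$. Therefore
$$\Omega_0\rho_*(v)=U(v)+\frac{15}4\ln\frac{a(x)+b(x)}2+\frac{15}{16}\int_x^1\frac{b(s)}{a(s)+b(s)}\frac{ds}s .$$
By (A.3), the sum of the last two terms has derivative $1/(1-x)$. As $x\to1$, it differs from $-\ln(1-x)$ by $o(1)$. So it equals $F$. ∎
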